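\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath}
\usepackage[top=2.2cm, bottom=2.5cm, left=2.5cm, right=2.5cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\HH}{\mathbb H}
\newcommand{\DD}{\mathbb D}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\CC}{\mathbb C}
\newcommand{\GG}{\mathbb G_{\mathrm m}}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[The number of unlikely intersections on a curve]{The number of unlikely intersections\\ on a curve in a torus}
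\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bombieri, Masser and Zannier proved that a curve in $\GG^n$ on which no nontrivial monomial is constant has only finitely many points in algebraic subgroups of dimension $n-2$. We show that the number of these points is almost linear in the degree plus the genus, and so almost quadratic in the degree. Both exponents are best possible for every $n$. The logarithmic height of the curve and the degree of its field of definition enter only to an arbitrarily small power. The main step is a counting theorem for rational points on a Grassmannian, valid for all such curves over $\CC$, whose constant is proportional to the Euler characteristic. Its proof uses potential theory on hyperbolic surfaces in place of o-minimality.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be an irreducible closed curve in $\GG^n$, with $n\ge2$. We call $X$ \emph{transverse} if no monomial $x^a=x_1^{a_1}\cdots x_n^{a_n}$ with $a\neq0$ is constant on $X$. We write $X_{(n-2)}$ for the set of points $P\in X$ such that
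\begin{equation}\label{rel}
x(P)^a=x(P)^b=1\quad\text{for some linearly independent }a,b\in\ZZ^n .
\end{equation}
Bombieri, Masser and Zannier \cite[Theorem 2]{BMZ} proved that this set is finite when $X$ is transverse and defined over $\Qbar$. Capuano, Masser, Pila and Zannier \cite{CMPZ} found a second proof, by counting rational points on a definable subset of a Grassmannian. One of their aims was to estimate the cardinality of $X_{(n-2)}$ more uniformly.

Here we find the correct exponent for this cardinality in terms of the geometry of the curve. Let $d$ be the degree of the closure of $X$ in $\PP^n$, let $h(X)$ be its logarithmic height as in \cite{Hab}, and let $g$ be its geometric genus.

\begin{thm}\label{main}
Let $X\subset\GG^n$ be a transverse curve defined over a number field of degree $D$. For every $\epsilon>0$,
\[ |X_{(n-2)}|\le c(n,\epsilon)\,(d+g)^{1+\epsilon}\,\big(D(1+h(X))\big)^{\epsilon}. \]
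\end{thm}

As $g\le d^2/2$, the exponent of $d$ is at most $2+\epsilon$, whatever $n$ is. To see that the exponents cannot be lowered, take integers $1\le q\le p$ and the transverse curve
\[ x_1^p+x_2^q=2,\qquad x_i=x_1-i\quad(3\le i\le n). \]
It is defined over $\QQ$ and has $d=p$, $g\le pq/2$ and $h(X)\ll_n p$. The $pq$ points with $x_1^p=x_2^q=1$ lie in $X_{(n-2)}$, so $|X_{(n-2)}|\ge\frac23(d+g)$. These examples range from rational curves with $d$ points to curves with $d^2$ points. For rational curves the theorem takes the following form.

\begin{cor}\label{rational}
Let $f_1,\dots,f_n$ be quotients of polynomials of degree at most $d$ with integer coefficients of absolute value at most $H$. Suppose that they are multiplicatively independent modulo constants. Then there are at most $c(n,\epsilon)\,d^{1+\epsilon}(\log 2H)^\epsilon$ complex numbers $t$ for which $f_1(t),\dots,f_n(t)$ lie in $\CC^\times$ and satisfy two independent multiplicative relations.
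\end{cor}

Theorem \ref{main} comes from a counting theorem which involves no arithmetic invariant of $X$. Let $S_0$ be the normalization of $X$. It is a compact Riemann surface with $s$ points removed, where $3\le s\le(n+1)d$. We put
\[ \chi=2g-2+s,\qquad\text{so that }1\le\chi\le 2g+(n+1)d. \]
Let $N(X,T)$ be the number of points of $S_0$ at which (\ref{rel}) holds with all entries of $a,b$ at most $T$ in absolute value.

\begin{thm}\label{count}
For every transverse curve $X\subset\GG^n$ over $\CC$, every $T\ge1$ and every $\epsilon>0$,
\[ N(X,T)\le c(n,\epsilon)\,\chi\,(dT)^\epsilon . \]
\end{thm}

The counting theorem of \cite{CMPZ}, which rests on \cite{BP} and \cite{PW}, gives $c\,T^\epsilon$ on a compact piece of $X$, with an unspecified dependence of $c$ on the degree. The effective versions of the Pila--Wilkie theorem by Binyamini, Jones, Schmidt and Thomas \cite{BJST} and by Binyamini, Novikov and Zak \cite{BNZ} have constants that are polynomial in the degree, with exponents depending on the format of the set. Habegger's explicit height bound \cite{Hab}, which we use, is polynomial in the degree too.

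As far as we know, sharp exponents appear in the literature only for torsion points. Beukers and Smyth \cite{BS} obtained the bound $11d^2$ for $n=2$, and Mart\'inez \cite{Mar} treated higher dimensions. Their arguments depend on the Galois action on roots of unity, and do not apply to the points of infinite order that occur for $n\ge3$. For bounds of a different, $p$-adic kind in abelian varieties see \cite{DP}.

The obstacle to a linear constant is the following. The determinant method cuts the curve into at least $\chi$ pieces and produces a different auxiliary polynomial in the logarithms on each piece. Each of these polynomials can have about $\chi$ zeros, and the step has to be repeated several times. Our main tool, Proposition \ref{zero}, says that polynomials \emph{with small integer coefficients} have only about $\chi\log T$ zeros in total, even if a different one is chosen on each piece.

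The overall strategy is that of Pila and Zannier \cite{PZ}, as used in \cite{CMPZ}. The use of discs and annuli on which functions omit two values is borrowed from the complex cells of Binyamini and Novikov \cite{BN}. The induction on rational subspaces in Section \ref{zeros} is in the spirit of the non-divergence argument of Kleinbock and Margulis \cite{KM}.

\begin{rmk}
The Zilber--Pink conjecture for fibered powers leads to a bound depending only on $n$ and $d$ (compare \cite{St}), although it says nothing about the size of that bound. We expect that $|X_{(n-2)}|\le c(n)(d+g)$. We do not prove this: our method does not remove the last factor in Theorem \ref{main}. Nor do we treat curves that are not transverse but lie in no proper algebraic subgroup, for which finiteness is due to Maurin \cite{Mau}.
\end{rmk}

\section{Preliminaries}

We fix a transverse complex curve $X$. The letter $c$ and the symbol $O(\cdot)$ refer to positive constants, not always the same. They depend only on $n$ and on the auxiliary parameters $\epsilon,k,e,\rho,\beta$ that have been fixed at that point. We write $|\cdot|$ for the maximum norm and $\DD$ for the unit disc.

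Let $S=S_0\setminus F$ with $F$ finite, and put $\chi_S=\chi+|F|$. We write $S=\Gamma\backslash\HH$ and give $S$ its complete metric of curvature $-1$, which has area $2\pi\chi_S$. Balls $B(z,r)\subset\HH$, gradients, Laplacians and integrals refer to this metric. Functions on $S$ are also viewed as functions on $\HH$. Let $\iota$ be the minimum of $1$ and the injectivity radius.

We recall some consequences of the collar theorem \cite[Chapter 4]{Bu}. The function $\log\iota$ is Lipschitz with an absolute constant, and $\int_S\log(1/\iota)\le c\chi_S$. The surface is the disjoint union of a compact \emph{thick part}, where $\iota\ge1/c$, and of at most $c\chi_S$ \emph{thin annuli}. The thick part is covered by $O(\chi_S)$ balls of any fixed radius centred in it. A thin annulus $A$ has the form
\[ \{0<y<y_A\},\qquad y=-\log|t|,\quad y_A\le\infty, \]
where the holomorphic coordinate $t$ identifies a neighbourhood of $A$ with $\{-1<y<y_A+1\}$. If $\tilde A\subset\HH$ is a component of its preimage, the generator of the stabilizer of $\tilde A$ moves each point of $\tilde A$ by at most $1$. The sets $A\cap\{m\le y<m+1\}$, for $m\in\ZZ$, will be called \emph{shells}.

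Choose a holomorphic branch
\[ \ell=\frac1{2\pi i}(\log x_1,\dots,\log x_n):\HH\to\CC^n . \]
For $\gamma\in\Gamma$ we have $\ell(\gamma z)=\ell(z)+v_\gamma$ with $v_\gamma\in\ZZ^n$. By transversality, the vectors $v_\gamma$ attached to the punctures span $\QQ^n$. Hence $\ell(\HH)$ is Zariski dense in $\CC^n$.

If $\varphi:\DD\to S$ is holomorphic and injective, then $x_i\circ\varphi$ has no zeros and takes each value at most $d$ times. For such a function $|(\log x_i\circ\varphi)'(0)|\le4d$, by \cite[Theorem 5.1]{Hay}. Therefore
\begin{equation}\label{lip}
|\ell(z)-\ell(z')|\le c\,d/\iota(z)\qquad\text{if }\dist(z,z')\le\rho .
\end{equation}
In the same way, the derivative of $\ell$ with respect to $\log t$ is $O(d)$ on a thin annulus. Let $\gamma$ be the generator for $\tilde A$ that adds $2\pi i$ to $\log t$. Then $\ell-v_\gamma\log t/2\pi i$ is single valued, and has the same mean on all the circles $|t|=\text{const}$. So there is $p\in\ZZ^n$ with
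\begin{equation}\label{thin}
|v_\gamma|\le cd,\qquad \re\ell(z)\in p+\ZZ v_\gamma+O(d)\quad\text{for all }z\in\tilde A .
\end{equation}

For a locally integrable function $u$ on $\HH$, let $u^*$ be its convolution with a fixed smooth, radial, nonnegative kernel of integral $1$ supported in the open unit ball. This operation commutes with $\Gamma$ and with $\Delta$. If $u$ is subharmonic, then so is $u^*$, and $u\le u^*$. The value, gradient and Laplacian of $u^*$ at $z$ are $O(\int_{B(z,1)}|u|)$. Subtracting a Green potential gives two more rules. If $\Delta u\ge-M$ on $B(z,2)$, then $u(z)\le u^*(z)+cM$. If $|\Delta u|\le M$ there, then $u^*-u$ and its gradient are $O(M)$ at $z$.

\begin{lem}\label{harnack}
Let $\rho\ge1$. On $B(z,2\rho)$ let $u\not\equiv-\infty$ be subharmonic and let $\lambda$ be smooth, with $u\le\lambda$ and $|\Delta\lambda|\le M$. Put $m=\inf_{B(z,1)}(\lambda-u)$. Then
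\begin{enumerate}
\item[(i)] $u\le\lambda-m/c+cM$ on $B(z,\rho)$;
\item[(ii)] the integral of $\lambda-u$ and the Riesz mass of $u$ on $B(z,\rho)$ are at most $c(m+M)$.
\end{enumerate}
\end{lem}

\begin{proof}
There is a harmonic function $\lambda_0$ with $\lambda\le\lambda_0\le\lambda+cM$ on $B(z,2\rho)$. The function $u-\lambda_0$ is subharmonic and nonpositive, and its supremum on $B(z,1)$ lies between $-m-cM$ and $-m$. Now (i) is the two constants theorem. Part (ii) follows from the Poisson--Jensen formula and the submean inequality at a point where this supremum is almost attained.
\end{proof}

\begin{lem}\label{mass}
Let $\mu$ be smooth on $S$, with $\Delta\mu\ge-w$ for an integrable $w\ge0$. If $\mu\le o(y)$ as $y\to\infty$ in each cusp, then $\int_S|\Delta\mu|\le2\int_Sw$.
\end{lem}

\begin{proof}
In each cusp let $\bar\mu(y)$ be the mean of $\mu$ on the circle at level $y$. Then $\liminf\bar\mu'(y)\le0$. By Green's formula, $\int\Delta\mu\le o(1)$ along a suitable exhaustion of $S$. So the positive part of $\Delta\mu$ has no more mass than the negative part.
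\end{proof}

From now on $T$ is a number with $T\ge\max(2,d,\chi_S)$.

\begin{defn}
A \emph{weight} is a smooth function $K$ on $S$ such that
\[ K\ge\log(T/\iota),\qquad|\nabla K|+|\Delta K|\le cK,\qquad\int_SK\le c\,\chi_S\log T . \]
\end{defn}

A weight varies by a bounded factor on a ball of bounded radius. We shall use this without comment. If $w\ge0$ and $\int_Sw\le c\chi_S\log T$, then \emph{there is a weight $K\ge w^*$}. Indeed, the kernel $(\cosh\dist)^{-2}$ is integrable on $\HH$ and dominates its own derivatives. So we can take a large multiple of its convolution with $w+\log(T/\iota)$.

\begin{lem}\label{two}
Let $\varphi:\DD\to S_0$ be holomorphic and injective, with $\varphi^{-1}(F)=\{\frac12,-\frac12\}$. Let $V\subset S$ be the cusp neighbourhood of area $1$ around $\varphi(\frac12)$. Then $\iota(\varphi(0))\ge1/c$, and $K(\varphi(0))\le c\int_VK$ for every weight $K$.
\end{lem}

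\begin{proof}
The cusp neighbourhoods of area $1$ are embedded and pairwise disjoint. Apply the Schwarz--Pick lemma on $\DD\setminus\{\pm\frac12\}$. Circles of a small fixed radius around $\pm\frac12$ are mapped to loops of length less than $\frac12$, and these lie in the neighbourhoods of the two cusps. The segment joining the circles is mapped to a path of bounded length, which must cross $\partial V$. So $\varphi(0)$ is at bounded distance from $\partial V$, and both assertions follow.
\end{proof}

\section{On the zeros of integer polynomials in the logarithms}\label{zeros}

Fix $k\ge1$, and let $\cV$ be the space of real polynomials of degree at most $k$ in $Y=(Y_1,\dots,Y_n)$. For $z\in\HH$, let $\|R\|_z$ be the Euclidean norm of the coefficients of $R(\re\ell(z)+Y)$. Let $\cP(z,H)$ be the set of nonzero $R\in\cV\cap\ZZ[Y]$ with $\|R\|_z\le H$.

\begin{prop}\label{zero}
For all $k,e,\rho\ge1$ there is a weight $K$ with the following property: for every $z\in\HH$ and every $R\in\cP(z,T^e)$, the function $R\circ\ell$ has at most $K(z)$ zeros in $B(z,\rho)$.
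\end{prop}

The idea is that a polynomial can have many zeros in a ball only if it is extremely small there. The extremely small polynomials span a rational subspace. Where this subspace has the largest possible dimension, it cannot change from one ball to the next. Its size then defines a function on $S$, whose Laplacian is controlled by Lemma \ref{mass}. We take this function as a new unit of size and repeat.

We need some more notation. The group $\Gamma$ acts on $\cV$ by $(\gamma R)(Y)=R(Y-v_\gamma)$. We have $(\gamma R)(\ell(\gamma z))=R(\ell(z))$ and $\|\gamma R\|_{\gamma z}=\|R\|_z$. Moreover
\begin{equation}\label{norms}
\|R\|_{z'}\le c\,\big(1+|\re\ell(z)-\re\ell(z')|\big)^k\,\|R\|_z .
\end{equation}
Let $E\ne0$ be a subspace of $\cV$ defined over $\QQ$. Its \emph{height at $z$} is the least $H$ such that $E$ is spanned by elements of $\cP(z,H)$. We put
\[ \Phi_E(z)=\log\max\{|R(\ell(z))|:R\in E,\ \|R\|_z\le1\}. \]
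Suppose that $E$ has a basis $R_1,\dots,R_j\in\cP(z,T^e)$, and let $K$ be any weight. By (\ref{lip}) and (\ref{norms}), $\log\|R_i\|_{z'}\le cK(z)$ for $z'\in B(z,\rho)$. The norm of $R_1\wedge\dots\wedge R_j$ at $z'$ is at least $1/c$, because an integer translation reduces us to the case $|\re\ell(z')|\le1$. So Cramer's rule gives
\begin{equation}\label{Phi}
\Phi_E=u+O(K(z))\quad\text{on }B(z,\rho),\qquad\text{where }u=\log\max_i|R_i\circ\ell| .
\end{equation}
As $u$ is subharmonic, it follows that at the point $z$ we have
\begin{equation}\label{Phistar}
\Delta\Phi_E^*\ge-cK,\qquad\Phi_E\le\Phi_E^*+cK .
\end{equation}

\begin{proof}[Proof of Proposition \ref{zero}]
We prove the following statement by descending induction on $j$, for $0\le j\le\dim\cV$.

\medskip
\noindent$(\mathrm Z_j)$ \emph{For all $e\ge1$ and $\rho\ge10$ there are a weight $K$ and a smooth function $\lambda$ on $S$, with $|\Delta\lambda|\le K$, which satisfy the conditions below. Call $R\in\cP(z,T^e)$ \emph{small at $z$} if $\log|R\circ\ell|\le\lambda-K$ on $B(z,1)$. Then, for every $z\in\HH$,}
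\begin{enumerate}
\item[(a)] \emph{the polynomials small at $z$ span a space of dimension at most $j$;}
\item[(b)] \emph{if $R\in\cP(z,T^e)$ is not small at $z$, then $R\circ\ell$ has at most $cK(z)$ zeros in $B(z,\rho)$;}
\item[(c)] \emph{if $R$ is small at $z$, then $\log|R\circ\ell|\le\lambda$ on $B(z,\rho)$.}
\end{enumerate}
\medskip

For $j=0$ no polynomial is small, and (b) is the proposition.

First let $j=\dim\cV$, and let $K_0$ be any weight. The space $\cV$ has height $O(1)$ at every point, and $\Phi_\cV=k\log(1+|\im\ell|)+O(1)$. So $\mu=\Phi_\cV^*$ is a smooth function on $S$, it is at most $o(y)$ in the cusps, and $\Delta\mu\ge-cK_0$. By Lemma \ref{mass}, $\int_S|\Delta\mu|\le c\chi_S\log T$. Put $\lambda=\mu^*+c_1K_0$ with $c_1$ large. By (\ref{Phistar}), every $R\in\cP(z,T^e)$ satisfies $\log|R\circ\ell|\le\lambda$ on $B(z,2\rho)$. As $|\Delta\lambda|\le|\Delta\mu|^*+cK_0$, there is a weight $K\ge|\Delta\lambda|$. Now (a) and (c) are clear, and (b) follows from Lemma \ref{harnack}(ii).

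Next assume $(\mathrm Z_j)$ with $j\ge1$, and let $e,\rho$ be given. Let $c_0$ be a large constant depending only on $n$ and $k$. We apply $(\mathrm Z_j)$ with $e'=e+2c_0$ and $40\rho$ in place of $e$ and $\rho$. Until further notice $K$, $\lambda$ and the word ``small'' refer to this choice.

\medskip
\noindent\emph{Step 1: subspaces of small polynomials.}
Let $E$ be a rational subspace of dimension $j$, and put $\sigma_E=\Phi_E^*-\lambda$. This is a smooth function on $\HH$. We say that $E$ is \emph{low at $z$} if all the elements of $E\cap\cP(z,T^{e'})$ are small at $z$. We say that $E$ is \emph{present at $z$} if it is spanned by polynomials small at $z$. A subspace that is low at $z$ and has height at most $T^{e'}$ there is present at $z$. By (a), a subspace present at $z$ contains every polynomial small at $z$. In particular it is unique.

Let $E$ be present at $z$, and form $u$ as in (\ref{Phi}) from a basis of small polynomials. By (c), Lemma \ref{harnack} applies to $u$ and $\lambda$ with radius $20\rho$ and $M=cK(z)$. Part (ii) shows that $\sigma_E$, $\nabla\sigma_E$ and $\Delta\sigma_E$ are $O(m+K(z))$ at $z$. Part (i) shows that $\Phi_E\le\lambda-m/c+cK(z)$ on $B(z,20\rho)$, and in particular that $m\le c(|\sigma_E(z)|+K(z))$. Hence
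\begin{gather}
|\nabla\sigma_E(z)|+|\Delta\sigma_E(z)|\le c\,(|\sigma_E(z)|+K(z)),\label{grad}\\
\Phi_E\le\lambda-|\sigma_E(z)|/c+cK(z)\quad\text{on }B(z,20\rho).\label{spread}
\end{gather}
For $R\in E\cap\cP(z',T^{e'})$ we have $\log|R\circ\ell|\le\Phi_E+cK$ on $B(z',1)$. So by (\ref{spread}) we can fix a constant $C$ such that
\begin{equation}\label{low}
E\text{ present at }z\text{ and }\sigma_E(z)\le-CK(z)\quad\Longrightarrow\quad E\text{ is low on }B(z,10\rho).
\end{equation}

A \emph{seed} is a pair $(z_0,E)$ such that $E$ is present at $z_0$, has height at most $T^e$ at $z_0$, and satisfies $\sigma_E(z_0)<-CK(z_0)$. Its \emph{region} is the connected component $U$ of the open set $\{\sigma_E<-CK\}\subset\HH$ that contains $z_0$.

\medskip
\noindent\emph{Step 2: $E$ is present at every point at distance less than $5\rho$ from $U$.}
Join $z_0$ to such a point by a path in $U$ followed by a geodesic segment of length less than $5\rho$. Let $\alpha$ be a closed initial piece of this path along which $E$ is present and has height at most $2T^{e+c_0}$. By (\ref{low}), $E$ is low on $B(z,3)$ for every $z\in\alpha$. (For points of the segment, apply (\ref{low}) at its origin.) We shall show that the height along $\alpha$ is in fact at most $T^{e+c_0}$. The height is continuous, so $\alpha$ can then be prolonged by a step that does not depend on $\alpha$. In this way we reach the end of the path.

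Let $L$ be the group of the $v\in\ZZ^n$ such that translation by $v$ preserves $E$. Suppose that $z,z'\in\alpha$ and $\gamma\in\Gamma$ satisfy
\[ \dist(z,\gamma z')\le2,\qquad|\ell(z)-\ell(\gamma z')|\le cd . \]
Then $\gamma E$ is low at $z$. By (\ref{norms}) its height at $z$ is at most $cd^kT^{e+c_0}\le T^{e'}$. So $\gamma E$ is present at $z$. By uniqueness $\gamma E=E$, that is, $v_\gamma\in L$.

Now consider the map $\re\ell:\alpha\to\RR^n/L$. Cover the thick part by $O(\chi_S)$ unit balls centred in it. By the remark just made and (\ref{lip}), the points of $\alpha$ lying over one of these balls have an image of diameter $O(d)$. An arc of $\alpha$ lying over a thin annulus also has an image of diameter $O(d)$: apply the remark with $z'=z$ and $\gamma$ the generator, and then use (\ref{thin}). Such an arc, if maximal, either is all of $\alpha$ or has an endpoint over the thick part. So the image of $\alpha$ is covered by $O(\chi_S)$ sets of diameter $O(d)$. Being connected, it has diameter $O(\chi_Sd)$.

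Thus for $z\in\alpha$ there is $v\in L$ with $|\re\ell(z)-\re\ell(z_0)-v|\le c\chi_Sd$. Translating by $v$ a basis of $E$ in $\cP(z_0,T^e)$, we see that the height at $z$ is at most $c(\chi_Sd)^kT^e\le T^{e+c_0}$. The constants in this step depend only on $n$ and $k$, so the choice of $c_0$ is legitimate.

\medskip
\noindent\emph{Step 3: the new function.}
By Step 2, all the regions that meet a given unit ball belong to the same subspace $E$. Fix a smooth function $\Theta$ on $(-\infty,0]$ such that $\tau\le\Theta(\tau)\le0$, with $\Theta(\tau)=0$ for $\tau\ge-2C$ and $\Theta(\tau)=\tau$ for $\tau\le-3C$. Define
\[ G=K\,\Theta(\sigma_E/K)\quad\text{on the region of each seed }(z_0,E),\qquad G=0\quad\text{elsewhere.} \]
At a boundary point of the union of the regions we have $\sigma_E=-CK$, so $G$ vanishes near that point. Hence $G$ is well defined and smooth. It is $\Gamma$-invariant, because $\Gamma$ permutes the seeds.

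On a region, at points where $\sigma_E\ge-3CK$, inequality (\ref{grad}) gives $|\Delta G|\le cK$. At the other points $G=\Phi_E^*-\lambda$, and (\ref{Phistar}) gives $\Delta G\ge-cK$. Since $G\le0$, Lemma \ref{mass} applies to $G$. So $\mu=\lambda+G$ satisfies
\[ \mu\le\lambda,\qquad\Delta\mu\ge-cK,\qquad\int_S|\Delta\mu|\le c\chi_S\log T . \]

Let $R$ be small at $z$, and let $z'\in B(z,4\rho)$. If $z'$ lies in no region, then $\log|R(\ell(z'))|\le\mu(z')$ by (c). If $z'$ lies in a region belonging to $E$, then $E$ is present at $z$ and at $z'$ by Step 2. So $R\in E$, and at the point $z'$ we have
\[ \log|R\circ\ell|\le\Phi_E+cK\le\Phi_E^*+cK\le\mu+cK . \]
Put $\lambda'=\mu^*+c_1K$ with $c_1$ large. We have shown that
\begin{equation}\label{major}
R\text{ small at }z\quad\Longrightarrow\quad\log|R\circ\ell|\le\lambda'\text{ on }B(z,4\rho).
\end{equation}
Also $\lambda'\le\lambda+cK$, and there is a weight $K_1\ge K+|\Delta\lambda'|$.

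\medskip
\noindent\emph{Step 4: proof of $(\mathrm Z_{j-1})$.}
We use $\lambda'$ and $K'=C'K_1$, with $C'$ large. Call $R\in\cP(z,T^e)$ \emph{very small at $z$} if $\log|R\circ\ell|\le\lambda'-K'$ on $B(z,1)$. A very small polynomial is small, so (\ref{major}) gives (c). Let $R\in\cP(z,T^e)$ not be very small. If it is not small, the old property (b) bounds its zeros. If it is small, (\ref{major}) and Lemma \ref{harnack}(ii) do so. This proves (b).

Finally, suppose that $j$ independent polynomials are very small at $z$. Their span $E$ is present at $z$ and has height at most $T^e$ there. By (\ref{major}), Lemma \ref{harnack}(i) and (\ref{Phi}),
\begin{equation}\label{last}
\Phi_E^*\le\lambda'-(C'/c-c)K_1(z)\quad\text{on }B(z,1),
\end{equation}
with $c$ independent of $C'$. For $C'$ large this gives $\sigma_E<-3CK$ on $B(z,1)$. So $(z,E)$ is a seed, and $\mu=\Phi_E^*$ on $B(z,1)$. Averaging (\ref{last}) yields $\mu^*(z)\le\lambda'(z)-(C'/c-c)K_1(z)$. For $C'$ large this contradicts the definition of $\lambda'$. So (a) holds with $j-1$.
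\end{proof}

\section{Proof of Theorems \ref{main} and \ref{count}}

The argument has four parts.
\begin{enumerate}
\item \textbf{Few clusters.} We show that fewer than $\chi$ well separated discs of $S_0$ can contain $T^\epsilon$ of our points each. Otherwise we could puncture the surface near each disc, and Proposition \ref{zero} would give one disc on which integer polynomials have few zeros. The counting result of the Appendix rules this out.
\item \textbf{Points in the thin annuli.} This leaves points spread along long annuli. A second puncturing shows that they occupy few shells, and Theorem \ref{count} follows.
\item \textbf{A bound for the exponents.} We compare Theorem \ref{count} with the size of a Galois orbit.
\item \textbf{End of the proof.} We insert the resulting value of $T$ into Theorem \ref{count}.
\end{enumerate}

For Theorem \ref{count} we may replace $T$ by a large multiple of $d^2T$. So we assume that $T/d^2$ exceeds a large constant, and we prove that $N(X,T)\le c\chi T^{2\epsilon}$. All the surfaces used below have $\chi_S\le6\chi\le T$. Let $\Sigma\subset S_0$ be the set counted by $N(X,T)$. It is finite because $X$ is transverse. Put $Q=\lceil C_0T^\epsilon\rceil$, with $C_0=C_0(n,\epsilon)$ large.

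\medskip
\noindent\textbf{4.1 Few clusters.}
\medskip

Write $B_0$, $\dist_0$ and $\iota_0$ for the balls, the distance and the function $\iota$ of the surface $S_0$ itself. A \emph{cluster} is a ball $B_0(P,r)\subset S_0$, with $r\le\iota_0(P)/20$, that contains at least $Q$ points of $\Sigma$.

\begin{claim}
There do not exist $\chi$ clusters $B_0(P_i,r_i)$ for which the balls $B_0(P_i,20r_i)$ are pairwise disjoint.
\end{claim}

\begin{proof}[Proof of the claim]
Suppose that they exist. Let $\varphi_i:\DD\to B_0(P_i,20r_i)$ be conformal, with $\varphi_i(0)=P_i$. Then $B_0(P_i,r_i)\subset\varphi_i(\frac18\DD)$. Let $S$ be $S_0$ with all the points $\varphi_i(\pm\frac12)$ removed, so that $\chi_S=3\chi$. Take $k=k(n,\epsilon/4)$ from Proposition \ref{disc}. Let $K$ be the weight given by Proposition \ref{zero} for this $k$, for $\rho=2$ and for $e$ large in terms of $n$ and $k$. By Lemma \ref{two}, $\sum_iK(P_i)\le c\int_SK\le c\chi\log T$. We fix $i$ with $K(P_i)\le c\log T$.

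The restriction of $\varphi_i$ to $\frac12\DD$ lifts to a map $\tilde\varphi$ into the universal cover of $S$. Put $z=\tilde\varphi(0)$. By the Schwarz--Pick lemma, $\tilde\varphi(\frac14\DD)\subset B(z,2)$. Choose $v\in\ZZ^n$ with $|\re\ell(z)-v|\le1$, and put
\[ f(w)=\ell(\tilde\varphi(w/4))-v\qquad(w\in\DD). \]
If $R\ne0$ has degree at most $k$ and integer coefficients bounded by $T^{2k}$, then $R(Y-v)\in\cP(z,T^e)$. So $R\circ f$ has at most $c\log T$ zeros.

A point of $\Sigma$ in the cluster gives a point $w$ with $|w|\le\frac12$ at which $a\cdot f(w)$ and $b\cdot f(w)$ are integers. By (\ref{lip}) and Lemma \ref{two}, these integers are bounded by $cdT\le T^2$. Proposition \ref{disc}, with $T^2$ in place of $T$, now gives $Q\le c(\log T)^cT^{\epsilon/2}$. This is false for $C_0$ large.
\end{proof}

The radii of the clusters are bounded below, since $\Sigma$ is finite and $Q\ge2$. We choose clusters $B_0(P_i,r_i)$ one after another. At each stage we consider those whose $20$-fold dilate misses the dilates already chosen, and take one whose radius is at most twice the infimum of their radii. By the claim, the process stops with a set $F_1$ of fewer than $\chi$ centres.

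Let $B_0(P,r)$ be any cluster, and let $i$ be the first index for which the two dilates meet. Then $r_i\le2r$, so $\dist_0(P,F_1)\le60r$. Put $S_1=S_0\setminus F_1$ and, for $P\in S_1$,
\[ r(P)=\min\{\iota_0(P),\dist_0(P,F_1)\}. \]
It follows that $B_0(P,r(P)/100)$ is never a cluster.

Now let $\varphi:\DD\to S_1$ be holomorphic and injective, with $\varphi(0)=P$. Lift it to the universal cover of $S_0$, viewed as the unit disc with $P$ at the origin. The lift is univalent. It omits the unit circle, the other preimages of $P$, and the preimages of $F_1$. So it omits a value of modulus $O(r(P))$. By Koebe's theorems, $\varphi(\eta\DD)\subset B_0(P,r(P)/100)$ for an absolute constant $\eta>0$. Hence $\varphi(\eta\DD)$ contains fewer than $Q$ points of $\Sigma$.

The thick part of $S_1$ is covered by $O(\chi)$ sets of the form $\varphi(\eta\DD)$, and each shell of $S_1$ is covered by $O(1)$ of them. If $J$ is the number of shells of $S_1$ that meet $\Sigma$, we obtain
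\begin{equation}\label{total}
|\Sigma|\le\chi+cQ(\chi+J).
\end{equation}

\medskip
\noindent\textbf{4.2 Points in the thin annuli.}
\medskip

We prove that $J\le c\chi Q$. Suppose not. There are only $O(\chi)$ thin annuli, so we can form $\chi$ disjoint runs, each made of $Q+10$ successive occupied shells of one annulus. Dropping a few shells at the ends of each run, we obtain $\chi$ annuli $A_i=\{m_i<y<m_i'\}$ with two properties. The points of $\Sigma\cap A_i$ occupy at least $Q$ shells. The larger annuli $\{m_i-2\le y\le m_i'+2\}$ are pairwise disjoint and lie in the thin annuli of $S_1$.

Choose a point $P_i$ at level $m_i-1$ and a point $P_i'$ at level $m_i'+1$. Around each of them take the disc of radius $1$ in the coordinate $\log t$, and remove the two points of that disc required by Lemma \ref{two}. Let $S\subset S_1$ be the resulting surface. By the Schwarz--Pick lemma, in the metric of $S$ the two boundary circles of $A_i$ have bounded length, and lie at bounded distance from $P_i$ and $P_i'$ respectively.

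Apply Proposition \ref{zero} to $S$, with $k=1$, $e=4$ and $\rho$ a large absolute constant. By Lemma \ref{two} there is an index $i$ such that
\[ \int_{A_i}K+K(P_i)+K(P_i')\le c\log T . \]
Let $\tilde A$ be a component of the preimage of $A_i$ in the universal cover of $S$, and let $\gamma$ generate its stabilizer. Property (\ref{thin}) concerns only the branches of $\ell$ on the annulus, so it holds on $\tilde A$ for some $p\in\ZZ^n$. Put
\[ \Lambda=\{(a,m)\in\ZZ^n\times\ZZ:a\cdot v_\gamma=0\},\qquad\psi_{(a,m)}=a\cdot(\ell-p)-m . \]
These functions are single valued on $A_i$.

Let $(a,m)\in\Lambda$ with $0<|(a,m)|\le2T^3$. By (\ref{thin}), the polynomial $a\cdot(Y-p)-m$ lies in $\cP(z,T^4)$ for every $z$ in the closure of $\tilde A$. We count the zeros of $\psi_{(a,m)}$ in $A_i$. If a lift of a zero is within distance $1$ of $\partial\tilde A$, then some lift lies in $B(z,\rho)$, where $z$ is one of two fixed points of $\partial\tilde A$. There are $O(K(P_i)+K(P_i'))$ such zeros. Any other zero contributes the area of a unit ball to the integral over $A_i$ of the number of zeros in $B(z,1)$. So there are $O(\int_{A_i}K)$ of these. Altogether $\psi_{(a,m)}$ has at most $c\log T$ zeros in $A_i$.

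Now take a point of $\Sigma\cap A_i$, with relations $a,b$. Put $a'=a$ if $a\cdot v_\gamma=0$, and $a'=(b\cdot v_\gamma)a-(a\cdot v_\gamma)b$ otherwise. Then $a'\ne0$, $a'\cdot v_\gamma=0$ and $|a'|\le cdT^2$. The value $m$ of $a'\cdot(\ell-p)$ at the point is an integer, and $|m|\le cd^2T^2$ by (\ref{thin}). So the point is a zero of $\psi_{(a',m)}$, where $|(a',m)|\le T^3$. Proposition \ref{annulus} now gives $Q\le c(\log T)^{n+2}$, which is false for $C_0$ large.

Therefore $J\le c\chi Q$, and (\ref{total}) gives $|\Sigma|\le c\chi Q^2\le c\chi T^{2\epsilon}$. This proves Theorem \ref{count}. \qed

\medskip
\noindent\textbf{4.3 A bound for the exponents.}
\medskip

Let $X$ be as in Theorem \ref{main}. We use the case of curves of the following explicit bounded height theorem.

\begin{thm}[{Habegger \cite[Theorem 11]{Hab}}]
Let $X\subset\GG^n$ be a transverse curve over $\Qbar$. Every point of $X$ lying in a proper algebraic subgroup has height at most $B=(2d)^{c(n)}(1+h(X))$.
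\end{thm}

Let $P=(\xi_1,\dots,\xi_n)\in X_{(n-2)}$. This point is algebraic; put $\delta=[\QQ(P):\QQ]$. Let $T_P$ be the least $T$ for which (\ref{rel}) holds with $|a|,|b|\le T$. We bound $T_P$ by a standard argument (compare \cite{LvdP}). The field $\QQ(P)$ contains $\omega\le2\delta^2$ roots of unity. By the theorem of Blanksby and Montgomery \cite{BM}, its other nonzero elements have height at least $\delta^{-3}/c$.

Renumber the coordinates so that $\xi_1,\dots,\xi_r$ is a maximal multiplicatively independent family. Then $r\le n-2$. Fix $j\in\{r+1,r+2\}$, and let $m\in\ZZ^{r+1}$ be a nonzero relation among $\xi_1,\dots,\xi_r,\xi_j$. Let $U\ge2$ be an integer. Dirichlet's theorem gives an integer $1\le q\le U^n$ and an integer vector $m'$ with $|m'-qm/|m||\le1/U$. Clearly $0<|m'|\le U^n$. The monomial with exponent $m'$ has height at most $nB/U$. For $U$ a large multiple of $\delta^3B$ it is therefore a root of unity, and $\omega m'$ is a relation. This relation must involve $\xi_j$, so the two values of $j$ give independent relations. Hence $T_P\le(2\delta B)^{c_2}$, with $c_2$ depending only on $n$.

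The conjugates of $P$ over the field of definition of $X$ lie on $X$ and satisfy the same relations. Theorem \ref{count} with $\epsilon=1/(2c_2)$ gives
\[ \delta\le D\,N(X,T_P)\le cD\chi\,(dT_P)^{1/(2c_2)} . \]
The two inequalities together show that
\[ T_P\le T_0:=\big(2dD(1+h(X))\big)^{c},\qquad\text{with $c$ depending only on $n$.} \]

\medskip
\noindent\textbf{4.4 End of the proof.}
\medskip

The number of points of $S_0$ above $X_{(n-2)}$ is thus $N(X,T_0)\le c\chi(dT_0)^\epsilon$. As $\chi\le c(d+g)$ and $\epsilon$ is arbitrary, Theorem \ref{main} follows, even with the points counted on the normalization.

For Corollary \ref{rational}, let $X$ be the closure of the image of $(f_1,\dots,f_n)$. It is a transverse rational curve over $\QQ$. If the parametrization has degree $m$, then $m\deg X\le nd$. The Chow form of $X$ divides a resultant formed from the $f_i$, so $h(X)\le(2d)^c\log2H$. Each point of $S_0$ has at most $m$ preimages, and the corollary follows. \qed

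\section*{Appendix}

We prove here the two local counting results used above. They concern arbitrary holomorphic functions, and their only hypothesis is a bound for the zeros of polynomials with small integer coefficients. The first is a version of the counting theorem of \cite{CMPZ}, proved by the determinant method of \cite{BP}.

\begin{lem}\label{omit}
Let $0\le r_1\le r_2$, and let $\delta>0$ be smaller than a suitable absolute constant. Let $\theta$ be holomorphic on $\{\delta^2r_1<|w|<\delta^{-2}r_2\}$ and omit $0$ and $1$. Put $A=\{w\ne0:r_1\le|w|\le r_2\}$. If $|\theta(w_0)|\le1$ for some $w_0\in A$, then $\theta=\theta(w_0)+O(\delta)$ on $A$.
\end{lem}

\begin{proof}
We may assume $r_1>0$. The circles $|w|=\delta r_1$ and $|w|=r_2/\delta$ have hyperbolic length $O(1/|\log\delta|)$ in the domain of $\theta$. The hyperbolic metric of $\CC\setminus\{0,1\}$ dominates a multiple of the spherical metric. So the images of these circles lie in two small closed spherical discs. The complement of the two discs is connected and contains one of the omitted values $0,1,\infty$. By the open mapping theorem, it does not meet the image of the annulus between the circles. That image is connected, so its spherical diameter is small. Hence $|\theta|\le2$ between the circles, and Cauchy's estimates for the Laurent coefficients give the result.
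\end{proof}

\begin{prop}\label{disc}
For every $\epsilon>0$ there is $k=k(n,\epsilon)$ with the following property. Let $f:\DD\to\CC^n$ be holomorphic, and let $T,\nu\ge2$. Suppose that $R\circ f$ has at most $\nu$ zeros for every nonzero $R\in\ZZ[Y]$ of degree at most $k$ with coefficients bounded by $T^k$. Let $W$ be the set of points $|w|\le\frac12$ at which
\[ a\cdot f(w)=a_0,\qquad b\cdot f(w)=b_0 \]
for some linearly independent $a,b\in\ZZ^n$ and some $a_0,b_0\in\ZZ$, all bounded by $T$. Then $|W|\le c\,\nu^cT^\epsilon$.
\end{prop}

\begin{proof}
Let $\mathrm{Gr}$ be the Grassmannian of linear subspaces of codimension $2$ in $\PP^n$, in its Pl\"ucker embedding. To each $w\in W$ we attach a rational point $L_w\in\mathrm{Gr}$ containing $(1:f(w))$, with integer coordinates bounded by $2T^2$. The condition $(1:Y)\in L$ is given by equations $F_i(Y,L)=0$ over $\ZZ$, linear in $L$ and of degree at most $1$ in $Y$.

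Let $Z\subset\mathrm{Gr}$ be a $\QQ$-irreducible subvariety of degree at most $\beta$, and put $W_Z=\{w\in W:L_w\in Z\}$. We shall find $s=s(n,\beta,\epsilon)$ for which the following holds, provided that $k$ is large in terms of $n,\beta,\epsilon$.

\smallskip
\noindent$(\ast)$ \emph{Apart from $O(\nu)$ points, $W_Z$ is the union of $O(\nu^2T^{2\epsilon})$ sets. On each of them the $L_w$ lie on a hypersurface of degree $s$ over $\QQ$ that does not contain $Z$.}
\smallskip

This is enough. We start with $Z=\mathrm{Gr}$ and apply $(\ast)$ to the components of the successive intersections, whose degrees are bounded by B\'ezout's theorem. After at most $2n-1$ steps the intersections are empty. It remains to rename $\epsilon$.

Put $q=\dim Z$. Let $N$ be the value at $s$ of the Hilbert function of $Z$, so that $N\ge s^q/q!$. Let $r$ be the value at $s$ of the Hilbert function of the ideal generated over $\QQ(Y)$ by $I(Z)$ and the $F_i(Y,\cdot)$. The pairs $(Y,L)$ with $(1:Y)\in L\in Z$ form a variety of dimension at most $q+n-2$. So its generic fibre over $Y$ is empty or has dimension at most $q-2$. The ideals in question are generated in degrees bounded in terms of $n$ and $\beta$, and such ideals have only finitely many Hilbert functions. Hence $r\le c(n,\beta)s^{q-2}$. We can therefore fix $s$ so that either $r=0$ or
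\begin{equation}\label{choice}
\frac N{2r}-1\ge\frac{4s}\epsilon .
\end{equation}

Choose $N$ monomials of degree $s$ that form a basis modulo $I(Z)$. For $w\in W_Z$, let $v_w\in\ZZ^N\setminus\{0\}$ be the vector of their values at $L_w$, so that $|v_w|\le cT^{2s}$. We must divide $W_Z$ into sets on which the $v_w$ do not span $\QQ^N$. We may assume that they span $\QQ^N$ on $W_Z$ itself. Then, by Cramer's rule, every monomial of degree $s$ is congruent modulo $I(Z)$ to a combination of the chosen ones with rational coefficients of height at most $T^c$.

Multiply the $F_i$ by the monomials of degree $s-1$, reduce modulo $I(Z)$, and clear denominators. This gives a matrix of rank $N-r$ over $\ZZ[Y]$. Keep $N-r$ independent rows, and call the result $M(Y)$. Its entries have degree at most $1$ and coefficients bounded by $T^c$, and
\[ M(f(w))\,v_w=0\qquad(w\in W_Z). \]
Let $M_I$ be its maximal minors. Let $F\subset\DD$ consist of $0$ and of the zeros of $R\circ f$, where $R$ runs over the nonzero polynomials among the $M_I$ and the $M_I-M_J$. For $k$ large, $|F|\le c\nu$. If $r=0$, then $W_Z\subset F$ and we are done.

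Let $r\ge1$. We split $W_Z\setminus F$ according to an index $I$ for which $|M_I(f(w))|$ is maximal, and consider one part $W'$. Each function $\theta_J=(M_J/M_I)\circ f$ is holomorphic on $\DD\setminus F$. It is constant or omits $0$ and $1$, and it has modulus at most $1$ on $W'$. The kernel of $M(f(w))$ has a basis $\xi_1(w),\dots,\xi_r(w)$ with entries among $0,1,\pm\theta_J(w)$. The coefficients of $v_w$ in this basis are some of its own coordinates.

Let $\delta=T^{-c}$ with $c$ large. For $w\in W'$ let $p$ be a nearest point of $F$, and put $\varrho(w)=|w-p|\le\frac12$. There are two cases.

\begin{itemize}
\item Suppose that $\varrho(w)$ is within a factor $\delta^{-3}$ of $1$, or of $|p-p'|$ for some other $p'\in F$. For $0<\tau<\frac14$, these points are covered by $O(\nu^2\tau^{-2}\log T)$ discs $|w-w_0|\le\tau\varrho(w_0)$ with $w_0\in W'$. By Schottky's theorem, the $\xi_i$ are $O(1)$ on $|w-w_0|\le\varrho(w_0)/2$. Take $N$ points of $W'$ in one of the small discs, and expand the determinant of their vectors $v_w$ by means of the Taylor series of the $\xi_i$ in $(w-w_0)/\varrho(w_0)$. A nonzero term uses each Taylor coefficient of each $\xi_i$ at most once. So its total order is at least $\sum_{m<N}\lfloor m/r\rfloor\ge N(N/2r-1)$. By (\ref{choice}), the determinant is $O(T^{2sN}\tau^{4sN/\epsilon})$. Its absolute value is less than $1$ if $\tau$ is a small multiple of $T^{-\epsilon/2}$.

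\item The other points lie in $O(\nu^2)$ annuli $r_1\le|w-p|\le r_2$, possibly with $r_1=0$, such that $\{\delta^2r_1<|w-p|<\delta^{-2}r_2\}\subset\DD\setminus F$. On one of these that meets $W'$, the $\xi_i$ are constant up to $O(\delta)$ by Lemma \ref{omit}. As $N>r$, the determinant of $N$ vectors $v_w$ is $O(T^{2sN}\delta)$. Again its absolute value is less than $1$.
\end{itemize}
These determinants are integers, so they vanish. This proves $(\ast)$.
\end{proof}

\begin{prop}\label{annulus}
Let $A=\{y_1<-\log|t|<y_2\}$ with $y_1,y_2$ finite, and let $T,\nu\ge2$. Let $\Lambda$ be a subgroup of $\ZZ^{n+1}$, and let $R\mapsto\psi_R$ be an additive map from $\Lambda$ to the holomorphic functions on $A$. Suppose that $\psi_R$ has at most $\nu$ zeros whenever $0<|R|\le2T$. Then the zeros of all the $\psi_R$ with $0<|R|\le T$ occupy at most $c\,\nu^{n+1}\log T$ shells.
\end{prop}

\begin{proof}
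We show by induction on $j$ that, for any subannulus and any set $\mathcal R$ of such vectors of rank $j$, the zeros occupy at most $c\nu^j\log T$ shells. For $j=0$ there is nothing to prove.

Let $R_1,\dots,R_j\in\mathcal R$ be independent, and let $\delta=T^{-c}$ with $c$ large. Discard the shells whose level is within $2|\log\delta|+2$ of an end of the subannulus, or of a zero of some $\psi_{R_i}$ or $\psi_{R_i}-\psi_{R_{i'}}$ with $i\neq i'$. This removes $O(\nu\log T)$ shells and leaves $O(\nu)$ annuli. In one of them choose a point $t_0$, and renumber so that $|\psi_{R_1}(t_0)|$ is the largest of the $|\psi_{R_i}(t_0)|$. By Lemma \ref{omit}, the quotients $\theta_i=\psi_{R_i}/\psi_{R_1}$ equal $\theta_i(t_0)+O(\delta)$ on this annulus.

Every $R\in\mathcal R$ has a nonzero multiple $\sum m_iR_i$ with integers $|m_i|\le cT^j$. If $\psi_R$ vanishes somewhere in the annulus, then $\sum m_i\theta_i(t_0)=O(T^j\delta)$. If this held for $j$ independent vectors $R$, Cramer's rule would give $1=\theta_1(t_0)=O(T^{j^2}\delta)$, which is false. So the vectors $R\in\mathcal R$ for which $\psi_R$ has a zero in this annulus form a set of rank less than $j$, and the induction hypothesis applies to them.
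\end{proof}

\end{document}
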